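# Mapping class groups and their actions are W*-superrigid

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the mapping class group of a non-exceptional surface is determined by its group von Neumann algebra. More generally, every group von Neumann equivalent to it is virtually isomorphic to it. We also prove that all its free ergodic probability measure preserving (pmp) actions are stably W*-superrigid. The proofs build on the transfer of rigidity and the intersection formula of Houdayer, Popa and Vaes.

## 1. Results

Throughout, $S$ is a connected orientable surface of genus $g$ with $n$ punctures. We assume that $\xi:=3g-3+n\ge 2$ and $(g,n)\ne(1,2),(2,0)$. We write $G$ for its extended mapping class group and fix a finite index subgroup $\Gamma<G$. Groups are countable and von Neumann algebras have separable predual.

**Theorem A.** *Let $\Lambda$ be any group and let $\pi:L\Gamma\to (L\Lambda)^t$ be an isomorphism, where $t>0$. Then $t=1$ and $\Lambda\cong\Gamma$. Moreover, there are an isomorphism $\delta:\Gamma\to\Lambda$, a character $\chi$ of $\Gamma$ and a unitary $w\in L\Lambda$ such that $\pi(u_h)=\chi(h)\,wv_{\delta(h)}w^*$ for all $h\in\Gamma$.*

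This applies, for example, to mapping class groups of closed surfaces of genus at least 3, and to the central quotients of braid groups on at least 4 strands.

A *fundamental domain* for a group action on a von Neumann algebra is a projection whose translates sum to 1. Following [IPR], a *coupling* of $\Gamma$ and $\Lambda$ is a semifinite algebra $(\mathcal N,\mathrm{Tr})$ with commuting trace preserving actions of the two groups, each having a fundamental domain of finite trace. The groups are then *von Neumann equivalent*. Measure equivalence is the case where $\mathcal N$ is abelian.

**Theorem B.** *If $\Lambda$ is von Neumann equivalent to $\Gamma$, there is a homomorphism $\Lambda\to G$ with finite kernel and finite index image.*

**Theorem C.** *Assume $\xi\ge3$. Let $\Gamma\curvearrowright X$ and $\Lambda\curvearrowright Y$ be free ergodic pmp actions, with $\Lambda$ arbitrary, such that*
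$$L^\infty(Y)\rtimes\Lambda=(L^\infty(X)\rtimes\Gamma)^t .$$
*Then the Cartan subalgebras $L^\infty(Y)$ and $L^\infty(X)^t$ are unitarily conjugate, and the actions are stably (that is, virtually) conjugate. If $t=1$ and all finite index subgroups of $\Gamma$ act ergodically, the actions are conjugate.*

### Previous results

Kida proved that $\Gamma$ is superrigid for measure equivalence [K2], and that all its free ergodic pmp actions are superrigid for orbit equivalence [K3].

The first W*-superrigid groups were constructed by Ioana, Popa and Vaes [IPV]. Later examples include amalgams [CI] and wreath-like products with property (T) [CIOS]. To my knowledge, Theorem A was not known for any mapping class group, and the conclusion of Theorem B was not known for any infinite group.

The first groups all of whose actions are W*-superrigid were found by Houdayer, Popa and Vaes [HPV]. Chifan, Ioana and Kida [CIK] proved this for mapping class groups in genus 0; see also [CK]. Their method uses iterated extensions of groups such as free or hyperbolic groups. For mapping class groups, such a structure is known only in genus at most 2. In arbitrary genus, Horbez, Huang and Lécureux [HHL] obtained rigidity among weakly compact actions.

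Theorem C is thus new in every genus at least 3. It concerns group measure space Cartan subalgebras; we do not prove uniqueness of arbitrary Cartan subalgebras.

### Method

We use two ideas from [HPV]. The first is transfer of rigidity through the comultiplication of the unknown group [HPV, Lemma 4], which originates in [PV]. The second is that the projections measuring intertwining into subgroups commute and satisfy $z(K_1\cap K_2)=z(K_1)z(K_2)$ [HPV, Proposition 6].

We apply these to stabilizers of curves. The deformation used in [HPV] is replaced by a boundary argument in the spirit of [Oz, BIP, IPR]. Transfer of rigidity then gives Theorem C.

For Theorems A and B, the intersection formula turns a self-coupling of $\Gamma$, such as the one defined by the comultiplication, into a quantum automorphism of the curve graph. We prove that every such quantum automorphism is classical. This plan follows Kida [K2], and the final step adapts an argument of Furman [Fu].

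## 2. Surfaces

Let $\mathcal C$ be the curve graph. Its vertices are the isotopy classes of essential non-peripheral simple closed curves, and $c\sim d$ means that $c\neq d$ and $i(c,d)=0$. A *multicurve* is a set of pairwise adjacent curves. Let $\mathcal S$ be the countable set of nonempty multicurves. Let $\Gamma_c$ be the group of orientation preserving elements of $\Gamma$ that fix $c$.

We use the following known facts; see [FM, FLP] for background.

**(S1)** $G=\operatorname{Aut}(\mathcal C)$ [Iv, Ko, Lu]. An element centralizing a finite index subgroup commutes with a power of every Dehn twist, so it is trivial. Hence $G$ and $\Gamma$ are icc.

**(S2)** The group $\Gamma_c$ is nonamenable and commutes with the Dehn twist $t_c$. If $i(d,d')>0$, then $\Gamma_d\cap\Gamma_{d'}$ fixes the infinitely many curves $t_d^kd'$. For $\sigma\in\mathcal S$, the only curves with finite orbit under $\bigcap_{c\in\sigma}\Gamma_c$ are those of $\sigma$.

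**(S3)** A finite filling set of curves has finite stabilizer. Every curve has $\Gamma$-translates $d_1,d_2,\dots$ any two of which fill: iterate a high power of a pseudo-Anosov element [MM]. If $\xi\geq3$, then $\Gamma$ contains two commuting nonamenable subgroups, supported on disjoint subsurfaces.

**(S4)** Let $\mathcal{ML}$ be the space of measured laminations, with its continuous intersection form, and let $\mathcal{PML}$ be its compact projectivization. Put
$$Z=\{[\lambda]\in\mathcal{PML}: i(\lambda,c)>0\text{ for all }c\in\mathcal C\}.$$
If $[\lambda]\in Z$, $\mu\neq0$ and $i(\lambda,\mu)=0$, then $[\mu]\in Z$ and the two laminations have the same support. The quotient of $Z$ by this relation is the Gromov boundary $\partial\mathcal C$ [Kl].

If $[\lambda]\notin Z$, the curves $c$ with $i(\lambda,c)=0$ fill a nonempty proper subsurface, whose essential boundary curves form an element of $\mathcal S$. Altogether we obtain an equivariant Borel map
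$$\kappa:\mathcal{PML}\to\partial\mathcal C\sqcup\mathcal S .$$
The value $\kappa([\lambda])$ depends only on the zero set of $i(\lambda,\cdot)$ in $\mathcal{ML}$.

**(S5)** For every quasi-invariant probability measure $\nu$, the action $\Gamma\curvearrowright(\partial\mathcal C,\nu)$ is amenable [K1, Ha]. Equivalently [ADR], there are Borel maps $\eta_j$ from $\partial\mathcal C$ to the unit sphere of $\ell^2\Gamma$ such that $\|\eta_j(gx)-L_g\eta_j(x)\|\to0$ in $\nu$-measure for every $g\in\Gamma$. Here $L$ is the left regular representation.

Let $\overline\Gamma$ be the Stone–Čech compactification of $\Gamma$, with its left and right translation actions.

**Lemma 1.** *There is a Borel map $b:\overline\Gamma\setminus\Gamma\to\partial\mathcal C\sqcup\mathcal S$ with $b(gxh)=g\,b(x)$ for all $g,h\in\Gamma$.*

*Proof.* Fix a point of Teichmüller space, with length function $\ell$. Its orbit map extends to a continuous equivariant map $\vartheta$ from $\overline\Gamma$ to the Thurston compactification. By proper discontinuity, $\vartheta$ maps $\overline\Gamma\setminus\Gamma$ into $\mathcal{PML}$. The equality $\vartheta(x)=[\lambda]$ means that the functions $c\mapsto\ell(k^{-1}c)$ converge projectively to $i(\lambda,\cdot)$ as $k\to x$.

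For fixed $h$, the ratio $\ell(h^{-1}c)/\ell(c)$ is bounded above and away from zero. So if $\vartheta(xh)=[\mu]$, the functions $i(\lambda,\cdot)$ and $i(\mu,\cdot)$ are within a constant factor of each other on $\mathcal C$. The same holds on $\mathcal{ML}$, because weighted curves are dense. They therefore have the same zero set, and we take $b=\kappa\circ\vartheta$. ∎

**Lemma 2.** *For compact $F\subset Z$ and $d\in\mathcal C$, only finitely many $g\in\Gamma_d$ satisfy $gF\cap F\ne\emptyset$.*

*Proof.* The set $\widetilde F=\{\lambda:[\lambda]\in F,\ i(\lambda,d)=1\}$ is compact. If the lemma fails, there are distinct $g_k\in\Gamma_d$ and $\lambda_k\in\widetilde F$ with $g_k\lambda_k\to\lambda\in\widetilde F$.

By (S3), for some curve $c$ the sequence $g_kc$ takes infinitely many values. Along a subsequence, $r_kg_kc\to\mu\neq0$ for some scalars $r_k\to0$. Then
$$i(\mu,d)=\lim r_k\,i(c,d)=0,\qquad i(\mu,\lambda)=\lim r_k\,i(c,\lambda_k)=0 .$$
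This contradicts (S4). ∎

## 3. The intersection formula and a boundary argument

Let $P=N\rtimes\Gamma$ be a tracial crossed product. Let $\mathcal M=\langle P,e_N\rangle$ be the commutant of the right action of $N$ on $L^2(P)$. We write $\hat x\in L^2(P)$ for the vector given by $x\in P$.

For $D\subset\Gamma$, let $e_D\in\mathcal M$ be the projection onto the closed span of the spaces $Nu_g$, $g\in D$. Put $\rho_g\hat x=\widehat{xu_g^*}$ and $\beta_g=\operatorname{Ad}\rho_g$. For $K<\Gamma$, the fixed point algebra $\mathcal M^K$ is $\langle P,e_{N\rtimes K}\rangle$. Its canonical trace is
$$\mathrm{Tr}_K=\tau\circ T_K,\qquad\text{where}\quad T_K(x)=\sum_{g\in\Gamma/K}\beta_g(x).$$
We write $\mathrm{Tr}$ when $K$ is trivial.

For a von Neumann subalgebra $Q\subset P$, Popa's theorem [P2, Section 2] says that the following are equivalent. When they hold we write $Q\prec N\rtimes K$.

- The algebra $Q'\cap\mathcal M^K$ contains a nonzero positive element with finite $\mathrm{Tr}_K$.
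- There is no sequence of unitaries $w_k\in Q$ with $\|e_{gKh}\hat w_k\|\to0$ for all $g,h\in\Gamma$.

As in [HPV, Section 4], define
$$I(Q,K)=\{x\in(Q'\cap\mathcal M^K)_+: T_K(x)\text{ is bounded}\},\qquad z(Q,K)=\bigvee_{x\in I(Q,K)}\operatorname{supp}x .$$
Part (c) below is [HPV, Proposition 6], whose proof does not need quasi-regularity.

**Lemma 3.**

(a) *$z(Q,K)\ne0$ if and only if $Q\prec N\rtimes K$.*

(b) *$z(Q,K)$ commutes with the normalizer of $Q$, and $\beta_g(z(Q,K))=z(Q,gKg^{-1})$. It is decreasing in $Q$, increasing in $K$, and unchanged when $K$ is replaced by a finite index subgroup.*

(c) *$z(Q,K_1)\,z(Q,K_2)=z(Q,K_1\cap K_2)$. In particular, these projections commute.*

(d) *Let $(x_\sigma)_{\sigma\in\mathcal S}$ be positive elements of $Q'\cap\mathcal M$ with $\sum x_\sigma\le1$ and $\beta_g(x_\sigma)=x_{g\sigma}$. Then $\operatorname{supp}x_\sigma\le z(Q,\Gamma_d)$ for every $d\in\sigma$.*

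*Proof.* (a) Elements of $I(Q,K)$ have finite trace. Conversely, a positive element $x\in Q'\cap\mathcal M^K$ of finite trace can be cut into $I(Q,K)$ by spectral projections of $T_K(x)$, which lie in $Q'\cap P$.

(b) Let $K_0<K$. Each $x\in I(Q,K_0)$ is dominated by $\sum_{k\in K/K_0}\beta_k(x)\in I(Q,K)$. If the index is finite, then also $I(Q,K)\subset I(Q,K_0)$. The other assertions are immediate.

(c) Put $K_0=K_1\cap K_2$ and $z_j=z(Q,K_j)$. For $x\in I(Q,K_1)$ and $y\in I(Q,K_2)$,
$$T_{K_0}(xyx)=\sum_{g\in\Gamma/K_1}\beta_g\Big(x\sum_{k\in K_1/K_0}\beta_k(y)\,x\Big)\le\|T_{K_2}(y)\|\,\|x\|\,T_{K_1}(x).$$
Hence $(1-z_0)xy=0$. Each $z_j$ is the increasing limit of the elements $x(1+x)^{-1}\in I(Q,K_j)$, as $x$ runs through that cone. So $(1-z_0)z_1z_2=0$. Since $z_0\le z_1,z_2$, we get $z_1z_2=z_0$.

(d) We have $x_\sigma\in I(Q,\operatorname{Stab}_\Gamma\sigma)$, and a finite index subgroup of $\operatorname{Stab}_\Gamma\sigma$ lies in $\Gamma_d$. Apply (b). ∎

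A $Q$-$N$-bimodule is *weakly coarse* if it is weakly contained in $L^2(Q)\otimes L^2(N)$. Weak containment is preserved by Connes tensor products [AD].

**Proposition 4.** *Let $H$ be a nonamenable group and let $Q\subset P$ be a copy of $LH$. Suppose that the $Q$-$N$-bimodule $L^2(P)$ is weakly coarse and that $Q'\cap P\not\prec N$. Then $\bigvee_{d\in\mathcal C}z(Q,\Gamma_d)=1$.*

*Proof.* **Step 1: an operator valued measure.** Choose unitaries $w_k\in Q'\cap P$ with $e_{\{g\}}\hat w_k\to0$ for all $g$. Fix a free ultrafilter $\omega$. For $f\in\ell^\infty\Gamma=C(\overline\Gamma)$, put
$$m(f)=\sum_g f(g)e_{\{g^{-1}\}},\qquad \Psi(f)=\lim_{k\to\omega}w_k^*\,m(f)\,w_k\in\mathcal M,$$
where the limit is weak. The map $\Psi$ is unital and positive, and it intertwines left translation with $\beta$. Extend it to bounded Borel functions on $\overline\Gamma$ by the Riesz representation theorem.

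We have $\Psi(\delta_g)\hat1=0$ for all $g$. By equivariance and right $N$-linearity, $\Psi(\delta_g)=0$. Thus $\Psi$ is concentrated on $\overline\Gamma\setminus\Gamma$.

We claim that $\Psi(f)$ commutes with $Q$ whenever $f$ is a bounded Borel function invariant under right translations. Fix $y,y'\in P$. For $x\in P$, define Radon measures on $\overline\Gamma$ by
$$\mu_x(\phi)=\lim_\omega\langle m(\phi)xw_k\hat y,w_k\hat y'\rangle,\qquad \mu'_x(\phi)=\lim_\omega\langle x\,m(\phi)w_k\hat y,w_k\hat y'\rangle ,$$
where $\phi\in C(\overline\Gamma)$. Both have norm at most $\|x\|_2\|y\|\|y'\|$.

If $x=au_g$ with $a\in N$, then $x\,m(\phi)=m(\phi(\cdot\, g))\,x$. So $\mu'_x$ is a right translate of $\mu_x$, and $\mu'_x(f)=\mu_x(f)$. By linearity and the norm bound, this equality holds for all $x\in P$. For $x\in Q$ it reads $\langle x\Psi(f)\hat y,\hat y'\rangle=\langle\Psi(f)x\hat y,\hat y'\rangle$, which proves the claim.

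Push $\Psi$ forward by the map $b$ of Lemma 1. We obtain an equivariant positive operator valued measure $\Phi$ on $\partial\mathcal C\sqcup\mathcal S$, of total mass 1, with values in $Q'\cap\mathcal M$. By Lemma 3(d), it suffices to prove that $\Phi(\partial\mathcal C)=0$. Assume otherwise.

**Step 2: dilation.** Let $\nu_0$ be the measure $\langle\Phi(\cdot)\hat1,\hat1\rangle$ on $\partial\mathcal C$. If all translates of a Borel set are $\nu_0$-null, then $\Phi$ vanishes on it, again by equivariance and right $N$-linearity. So $\nu_0\ne0$. Moreover, $\Phi|_{\partial\mathcal C}$ is absolutely continuous with respect to a quasi-invariant probability measure $\nu$, obtained as a weighted sum of the translates of $\nu_0$.

Let $\mathcal K$ be the Hilbert space generated by tensors $f\otimes\zeta$, with $f$ a bounded Borel function on $\partial\mathcal C$ and $\zeta\in L^2(P)$, under the inner product
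$$\langle f\otimes\zeta,f'\otimes\zeta'\rangle=\langle\Phi(\overline{f'}f)\zeta,\zeta'\rangle .$$
It is a $Q$-$N$-bimodule through the second factor. The maps $\zeta\mapsto f\otimes\zeta$ are bounded and bimodular, and their ranges are total. Hence $\mathcal K$ is contained in a multiple of $L^2(P)$, and so it is weakly coarse.

Multiplication in the first factor gives a spectral measure $E\ll\nu$ commuting with $Q$ and $N$. It is covariant for the unitaries $\tilde\rho_g(f\otimes\zeta)=gf\otimes\rho_g\zeta$. Letting $u_g^*$ act on the right by $\tilde\rho_g$ makes $\mathcal K$ a right module over the algebraic crossed product $P_0\subset P$.

**Step 3: amenability.** On $\mathcal K\otimes\ell^2\Gamma$, let $Q$ and $N$ act on the first factor, and let $u_g^*$ act on the right by $\tilde\rho_g\otimes L_g$. The map $\zeta\otimes_N u_g^*\mapsto\tilde\rho_g\zeta\otimes\delta_g$ identifies $\mathcal K\otimes_NL^2(P)$ with this module. It is therefore a weakly coarse $Q$-$P$-bimodule.

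Using (S5), define isometries
$$W_j:\mathcal K\to\mathcal K\otimes\ell^2\Gamma,\qquad W_j\zeta=\sum_gE\big(\eta_j(\cdot)(g)\big)\zeta\otimes\delta_g .$$
They are $Q$-$N$-bimodular. By dominated convergence, $W_j\tilde\rho_g-(\tilde\rho_g\otimes L_g)W_j\to0$ strongly. Consequently, for finite $F\subset H$, contractions $y_h\in P_0$ and $\zeta\in\mathcal K$,
$$\Big\|\sum_{h\in F}h\,\zeta\, y_h\Big\|\le\Big\|\sum_{h\in F}h\otimes y_h^{\rm op}\Big\|_{\min}\|\zeta\|\le\Big\|\sum_{h\in F}h\Big\|_{LH}\|\zeta\| .$$
The second inequality follows from the pointwise triangle inequality for vector valued $\ell^2$-functions on $H$.

Take $\zeta=1\otimes\hat1$, which is nonzero because $\nu_0\neq0$. By Kaplansky's density theorem we may let $y_h\to h^{-1}$ in $\|\cdot\|_2$. Then $h\zeta y_h=1\otimes\widehat{hy_h}\to\zeta$. Hence $|F|\le\|\sum_{h\in F}h\|_{LH}$ for every finite $F\subset H$. By Kesten's criterion $H$ is amenable, a contradiction. ∎

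## 4. The curve graph has no quantum symmetry

We adapt Bichon's definition [Bi] to countable graphs. A *quantum isomorphism* from one graph to another is a family of projections $p_{c,d}$ on a Hilbert space, with $c$ a vertex of the first graph and $d$ a vertex of the second, such that:

- **(Q1)** $\sum_dp_{c,d}=1$ for all $c$, and $\sum_cp_{c,d}=1$ for all $d$.
- **(Q2)** If $p_{c,d}p_{c',d'}\neq0$, then $c\sim c'$ if and only if $d\sim d'$.
- **(Q3)** If $c\sim c'$, then $p_{c,d}$ and $p_{c',d'}$ commute.

By (Q1), $p_{c,d}p_{c',d'}\ne0$ also implies that $c=c'$ if and only if $d=d'$.

For a set $F$ of vertices, let $\mathcal D(F)$ be the von Neumann algebra generated by all $p_{c,d}$ with $c\in F$. Call $F$ *classical* if $\mathcal D(F)$ is abelian. If $F$ is finite and classical, the nonzero products $\prod_{c\in F}p_{c,\phi(c)}$ are minimal projections of $\mathcal D(F)$ with sum 1. We call them its *atoms*.

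Write $\operatorname{lk}(\sigma)$ for the set of vertices adjacent to every element of $\sigma$, and $\operatorname{st}(e)=\{e\}\cup\operatorname{lk}(e)$.

We first treat the curve graph $\mathcal C_5$ of the five-punctured sphere. Write $a\approx b$ if $i(a,b)=2$. We use the following facts.

- The graph is connected and has no triangles. Distinct vertices have at most one common neighbour [Lu, Lemma 4.3].
- We have $a\approx b$ exactly when $a,b$ are distinct nonadjacent vertices of a pentagon, meaning a 5-cycle [Lu, Lemma 4.2 and the preceding paragraph].
- Each $(\operatorname{lk}(e),\approx)$ is the Farey graph [Lu, §3.2].
- The half twist $h_e$ about $e$ fixes $\operatorname{st}(e)$ pointwise. For $f\sim e$, it acts on the Farey graph $\operatorname{lk}(f)$ as $x\mapsto x+1$, in coordinates where $e=\infty$.

The first step below is related to Schmidt's argument for the Petersen graph [Sc].

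**Lemma 5.** *For every quantum automorphism of $\mathcal C_5$, the algebra $\mathcal D(\mathcal C_5)$ is abelian. It equals $\mathcal D(\operatorname{st}(e)\cup\operatorname{st}(f))$ for every edge $e\sim f$.*

*Proof.* Suppose that $a\sim e\sim b$, $a\ne b$ and $p_{a,d}p_{b,d'}\neq0$. Insert $1=\sum_mp_{e,m}$ between the two factors. This shows that the distinct vertices $d,d'$ have a common neighbour $m$, necessarily unique, and that
$$p_{a,d}\,p_{b,d'}=p_{a,d}\,p_{e,m}\,p_{b,d'}.\tag{1}$$

**Step 1: pentagons are classical.** Let $a_1,\dots,a_5$ be a pentagon. Choose $d_1,\dots,d_4$, put $P_j=p_{a_j,d_j}$, and suppose that $w=P_1P_2P_3P_4\neq0$. Then $d_1\sim d_2\sim d_3\sim d_4$.

Since $w=P_2P_1P_3P_4$, we have $P_1P_3\ne0$, and (1) gives $P_1P_3=P_1P_2P_3$. Therefore
$$w=P_1P_3P_4=P_1P_4P_3 .$$
Thus $P_1P_4\ne0$. By (1), the distinct vertices $d_1,d_4$ have a unique common neighbour $d_5$. With $P_5=p_{a_5,d_5}$, we get $P_1P_4=P_5P_1P_4$. Hence $P_5w=w$.

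Now $w=(P_5P_1P_2P_3)P_4$. Apply the same argument to the nonzero product in parentheses, using the rotated pentagon. The common neighbour of $d_5$ and $d_3$ is $d_4$, so $P_4w=w$. Then $w=(P_4P_5P_1P_2)P_3P_4$, and one more rotation gives $P_3w=w$. Clearly $P_1w=P_2w=w$.

So the range of $w$ consists of joint eigenvectors of the five algebras $\mathcal D(a_j)$. By (Q1), these ranges are total as $d_1,\dots,d_4$ vary. The five algebras therefore commute.

Each atom maps the pentagon to a pentagon. It follows that if $a\approx b$, then $\{a,b\}$ is classical, and $p_{a,d}p_{b,d'}\neq0$ implies $d\approx d'$.

**Step 2: determined vertices.** Let $F$ be finite and classical, let $E=\prod_{a\in F} p_{a,\phi(a)}$ be an atom, and let $c\notin F$. If $Ep_{c,d}\neq0$, then extending $\phi$ by $c\mapsto d$ gives an injective map preserving $\sim$ and $\approx$. If this condition determines $d$, then $E\le p_{c,d}$. If it determines $d$ for every atom, then $\mathcal D(c)\subset\mathcal D(F)$.

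This applies when $c$ is the common neighbour of two distinct vertices of $F$. It also applies when $F=\{e\}\cup T$, where $T$ is a Farey triangle in $\operatorname{lk}(e)$ and $c$ is the remaining vertex of an adjacent triangle, because each Farey edge lies in exactly two triangles. Any two Farey triangles are joined by a chain of adjacent ones. Hence
$$\mathcal D(\operatorname{st}(e))=\mathcal D(\{e\}\cup T)\quad\text{for every Farey triangle }T\subset\operatorname{lk}(e).\tag{2}$$

**Step 3: propagation.** For an edge $e\sim f$, put $\mathcal D_{e,f}=\mathcal D(\operatorname{st}(e)\cup\operatorname{st}(f))$. Take $a\in\operatorname{lk}(e)$ with $a\approx f$, and choose a pentagon $(a,e,f,b,x)$. Then $\{f,a,h_fa\}$ and $\{e,b,h_eb\}$ are Farey triangles in $\operatorname{lk}(e)$ and $\operatorname{lk}(f)$ respectively. By (2),
$$\mathcal D_{e,f}=\mathcal D(\{e,f,a,h_fa,b,h_eb\}).$$
Any two of these six vertices lie in one of the two triangles, or in the image of the pentagon under some $h_e^ih_f^j$ with $i,j\in\{0,1\}$. So $\mathcal D_{e,f}$ is abelian.

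The vertex $x$ is the common neighbour of $a$ and $b$, and $h_ex$ is the common neighbour of $a$ and $h_eb$. Moreover, $\{e,x,h_ex\}$ is a Farey triangle in $\operatorname{lk}(a)$. Step 2 gives $\mathcal D_{e,a}\subset\mathcal D_{e,f}$, and equality follows by symmetry.

Since the Farey graph and $\mathcal C_5$ are connected, $\mathcal D_{e,f}$ does not depend on the edge. ∎

**Theorem 6.** *For every quantum automorphism of $\mathcal C$, all the projections $p_{c,d}$ commute.*

*Proof.* For a pants decomposition $\Pi$, let $F(\Pi)$ be the set of curves intersecting at most one curve of $\Pi$. For distinct $e,f\in\Pi$, put $\sigma=\Pi\setminus\{e,f\}$ and $F_{e,f}=\sigma\cup\operatorname{lk}(\sigma)$. We claim that
$$F_{e,f}\text{ is classical, and }\ \mathcal D(F_{e,f})\subset\mathcal D(F(\Pi)).\tag{3}$$

Apart from pairs of pants, the complement of a multicurve with $\xi-2$ components consists of one piece of complexity 2 or two pieces of complexity 1. In the first case the link is isomorphic to $\mathcal C_5$ [Lu, Lemma 2.1]. In the second case it is complete bipartite.

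Suppose first that $\operatorname{lk}(\sigma)\cong\mathcal C_5$. By (Q3), $\mathcal D(\sigma)$ is central in $\mathcal D(F_{e,f})$. Let $E$ be an atom of $\mathcal D(\sigma)$, mapping $\sigma$ to a multicurve $\sigma'$. By (Q1)–(Q3), the projections $Ep_{c,d}$ define a quantum isomorphism from $\operatorname{lk}(\sigma)$ to $\operatorname{lk}(\sigma')$ on the range of $E$.

Take a pentagon $a_1,\dots,a_5$ in $\operatorname{lk}(\sigma)$ and a nonzero projection $Ep_{a_1,d}$. Insert the partitions of unity for $a_2,\dots,a_5$ between two copies of this projection. A nonzero term gives a closed walk of length 5 in $\operatorname{lk}(\sigma')$. So that graph is not bipartite, and it too is isomorphic to $\mathcal C_5$.

Lemma 5 now applies on every atom. The stars of $e$ and $f$ inside $\operatorname{lk}(\sigma)$ lie in $F(\Pi)$, so (3) follows.

In the bipartite case,
$$F_{e,f}=\sigma\cup\operatorname{lk}(\Pi\setminus\{e\})\cup\operatorname{lk}(\Pi\setminus\{f\})\subset F(\Pi),$$
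and curves in different terms of this union are adjacent. Since $\xi\ge2$, some other curve $f'\in\Pi$ borders a common pair of pants with $e$. Then $\operatorname{lk}(\Pi\setminus\{e\})\subset F_{e,f'}$ is classical by the first case. The same holds for $f$, and (3) is proved.

Any two elements of $F(\Pi)$ lie in a common $F_{e,f}$, so $F(\Pi)$ is classical. If $\Pi'$ is obtained from $\Pi$ by replacing one curve $e$, then each element of $F(\Pi')$ lies in some $F_{e,f}$. By (3) and symmetry, $\mathcal D(F(\Pi'))=\mathcal D(F(\Pi))$.

Any two pants decompositions are joined by such replacements [HT], and every curve belongs to a pants decomposition. Hence $\mathcal D(\mathcal C)=\mathcal D(F(\Pi))$ is abelian. ∎

## 5. Rigidity of self-couplings

Suppose that a group $K$ acts on $(\mathcal N,\mathrm{Tr})$, preserving the trace, with a fundamental domain $f$ of possibly infinite trace. We record three elementary facts; compare [IPR].

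**(F1)** The representation of $K$ on $L^2(\mathcal N)$ is a multiple of the regular representation, since it permutes the subspaces $s(f)L^2(\mathcal N)$. In particular, its coefficients vanish at infinity.

**(F2)** If $r\ge0$ and $\sum_ss(r)\le C$, then $\mathrm{Tr}(r)=\sum_s\mathrm{Tr}(f\,s(r)f)\le C\,\mathrm{Tr}(f)$.

**(F3)** The formula $x\mapsto\mathrm{Tr}(fxf)$ defines a faithful normal trace on $\mathcal N^K$ that does not depend on $f$. Indeed, for any fundamental domain $f'$ and $x\in\mathcal N^K$,
$$\mathrm{Tr}(fx^*xf)=\sum_s\|s(f')xf\|_2^2=\sum_s\|f'x\,s^{-1}(f)\|_2^2=\mathrm{Tr}(f'xx^*f').$$

Given an action of $\Gamma\times\Gamma$, an *equivariant family* is a family of positive elements $(q_\gamma)_{\gamma\in G}$ with $\sum q_\gamma=1$ and $(g,h)\cdot q_\gamma=q_{h\gamma g^{-1}}$.

**Lemma 7.** *Suppose that the action preserves a faithful normal trace. If an equivariant family consists of projections of finite trace, then it is the only equivariant family.*

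*Proof.* Let $(q_\gamma)$ be this family and let $(\tilde q_\gamma)$ be another. For fixed $\gamma$, the nonnegative function $\delta\mapsto\mathrm{Tr}(q_\gamma\tilde q_{\delta\gamma})$ is summable. It is invariant under conjugation by $\Gamma\cap\gamma\Gamma\gamma^{-1}$. By (S1) it vanishes for $\delta\neq1$. So $q_\gamma\tilde q_{\gamma'}=0$ whenever $\gamma\neq\gamma'$, and hence $\tilde q_\gamma=q_\gamma\tilde q_\gamma=q_\gamma$. ∎

**Theorem 8.** *Every coupling $\mathcal M$ of $\Gamma$ with itself contains a unique equivariant family. It consists of projections of finite trace.*

*Proof.* By (F2) and Lemma 7, it suffices to find an equivariant family of projections. Denote the two actions by $\alpha$ and $\beta$.

**Step 1: reduction to Section 3.** We may replace $\mathcal M$ by the coupling $\mathcal M\rtimes(\Gamma\times\Gamma)$. Indeed, the conditional expectation onto $\mathcal M$ sends an equivariant family of projections to an equivariant family, and by Lemma 7 the two families agree.

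So assume that $\alpha=\operatorname{Ad}\pi_1$ and $\beta=\operatorname{Ad}\pi_2$ for commuting unitary representations $\pi_1,\pi_2$ of $\Gamma$ in $\mathcal M$. Let $e$ be a finite trace fundamental domain for $\beta$, and normalize $\mathrm{Tr}(e)=1$. Put $N=e\mathcal Me$. The matrix units $\pi_2(g)e\pi_2(h)^*$ identify $\mathcal M$ with $N\bar\otimes B(\ell^2\Gamma)$, and $\pi_2$ with the right regular representation. This is the setting of Section 3, with $P=N\bar\otimes L\Gamma$ and $\pi_1(\Gamma)\subset P$.

If $f$ is a fundamental domain for $\alpha$, then $L^2(P)\cong\ell^2\Gamma\otimes fL^2(P)$, with $\pi_1$ acting on the first factor and $N$ acting on the right on the second. So $\pi_1$ extends to $L\Gamma$, and $L^2(P)$ is a weakly coarse $L\Gamma$-$N$-bimodule. By (F1),
$$\|e_{\{k\}}\widehat{\pi_1(g)}\|^2=\mathrm{Tr}(e_{\{k\}}\alpha_g(e))\to0\quad\text{as }g\to\infty .$$
Taking for $g$ the powers of $t_c$ that lie in $\Gamma$, we see that Proposition 4 applies to $\pi_1(\Gamma_c)''$.

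For subgroups $H,K<\Gamma$, put $z(H,K)=z(\pi_1(H)'',K)$. Define $z'(H,K)$ by exchanging the roles of the two actions. Thus $z'(H,K)$ is the join of the supports of the positive elements $y$, fixed by $\alpha(H)$ and $\beta(K)$, for which $\sum_{g\in\Gamma/H}\alpha_g(y)$ is bounded. Proposition 4, applied in both directions, gives
$$\bigvee_dz(\Gamma_c,\Gamma_d)=1\quad\text{for all }c,\qquad\bigvee_cz'(\Gamma_c,\Gamma_d)=1\quad\text{for all }d.\tag{4}$$

**Step 2: comparing the two directions.** We claim that
$$z(H,K)\,z'(H',K)\ne0\quad\Longrightarrow\quad[H:H\cap H']<\infty.\tag{5}$$
Choose $x$ and $y$ in the cones defining these two projections, with $xy\neq0$. Both lie in $\mathcal M^{\beta(K)}$, and $\alpha$ acts on this algebra by inner automorphisms. For $h\in H$ we therefore have $\mathrm{Tr}_K(x\alpha_h(y))=\mathrm{Tr}_K(xy)>0$. On the other hand, $\mathrm{Tr}_K(x)<\infty$ and $\sum_{h\in H/(H\cap H')}\alpha_h(y)$ is bounded. This proves (5).

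By (5) and (S2), $z(\Gamma_c,\Gamma_d)$ is orthogonal to $z'(\Gamma_b,\Gamma_d)$ for every $b\ne c$. For fixed $d$, the projections $z'(\Gamma_b,\Gamma_d)$, $b\in\mathcal C$, commute by Lemma 3(c) and have join 1. Hence $z(\Gamma_c,\Gamma_d)\le z'(\Gamma_c,\Gamma_d)$.

By symmetry the two projections are equal. Call their common value $p_{c,d}$. The orthogonality just proved, its symmetric version, and (4) give (Q1). By construction, $\alpha_g\beta_h(p_{c,d})=p_{gc,hd}$.

**Step 3: adjacency.** Let $c\sim c'$. Put $H=\Gamma_c\cap\Gamma_{c'}$ and $r_d=z(H,\Gamma_d)$. This projection dominates $p_{c,d}$ and $p_{c',d}$. By (5) and (S2), it is orthogonal to every other $p_{b,d}$. Thus
$$r_d=p_{c,d}+p_{c',d},\qquad\sum_dr_d=2 .$$
By the intersection formula, the $r_d$ commute and $r_dr_{d'}=z(H,\Gamma_d\cap\Gamma_{d'})$.

If $i(d,d')>0$, then (S2) shows that $r_dr_{d'}\le r_b$ for infinitely many curves $b$. Hence $r_dr_{d'}=0$, and so $p_{c,d}p_{c',d'}=0$. Together with the symmetric statement, this proves (Q2).

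For $d\ne d'$, using (Q1),
$$p_{c,d}p_{c',d'}=p_{c,d}\,r_dr_{d'}=p_{c,d}\,r_{d'}r_d=p_{c,d}p_{c',d'}p_{c,d}.$$
The last expression is self-adjoint. This proves (Q3), the case $d=d'$ being trivial.

**Step 4: conclusion.** By Theorem 6, all the $p_{c,d}$ commute. Their joint spectral measure lives on the space of maps $\mathcal C\to\mathcal C$. By (Q1) and (Q2), it is concentrated on $\operatorname{Aut}(\mathcal C)=G$, which is countable. So $q_\gamma=\bigwedge_cp_{c,\gamma c}$ is an equivariant family of projections. ∎

## 6. Proofs of Theorems B and A

**Proof of Theorem B.** Let $\mathcal N$ be a coupling, with finite trace fundamental domains $e$ for $\Gamma$ and $f$ for $\Lambda$. Separability is no restriction, since we may pass to the algebra generated by the translates of $e$ and $f$.

Put $\mathcal M=(\mathcal N\bar\otimes\mathcal N)^\Lambda$, where $\Lambda$ acts diagonally. Both $f\otimes1$ and $1\otimes f$ are fundamental domains for this action. So (F3) gives a $(\Gamma\times\Gamma)$-invariant trace on $\mathcal M$.

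The projection $\sum_{s\in\Lambda}s(f)\otimes s(e)$ is a fundamental domain for the second copy of $\Gamma$, of trace $\mathrm{Tr}(f)\mathrm{Tr}(e)$. Its flip is one for the first copy. Hence $\mathcal M$ is a self-coupling. (When $L\Gamma=L\Lambda$ and $\mathcal N=B(\ell^2\Lambda)$, it is the basic construction for the comultiplication of $L\Lambda$.) Let $(q_\gamma)$ be the family given by Theorem 8.

Now consider the fixed point algebra of $\mathcal N^{\bar\otimes3}$ under the diagonal action of $\Lambda$ and the action of $\Gamma$ on the middle factor. The fundamental domain $f\otimes e\otimes1$ gives it a trace by (F3). In leg notation, the projections $q_\gamma^{13}$ belong to this algebra and have finite trace.

Both sides of the following equation are equivariant families for the two outer copies of $\Gamma$. By Lemma 7 they are equal:
$$q^{13}_\gamma=\sum_{\delta\in G}q^{12}_\delta\,q^{23}_{\gamma\delta^{-1}}\,q^{12}_\delta .\tag{6}$$
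The summands have orthogonal supports and their sum is a projection, so each is a projection. Hence $q^{12}_\delta$ commutes with $q^{23}_{\delta'}$ for all $\delta,\delta'$. Lemma 7 also shows that the flip sends $q_\gamma$ to $q_{\gamma^{-1}}$.

Let $\mathcal Z\subset\mathcal N$ be generated by the slices $(\psi\otimes\mathrm{id})(q_\gamma)$, $\psi\in\mathcal N_*$. By the flip identity, the slices on the other side generate the same algebra. Thus $q_\gamma\in\mathcal Z\bar\otimes\mathcal Z$. The commutation just proved shows that $\mathcal Z$ is abelian. It is also $(\Gamma\times\Lambda)$-invariant.

Write $\mathcal Z=L^\infty(\Omega)$, with a nonsingular action of $\Gamma\times\Lambda$ on $\Omega$. The partition $(q_\gamma)$ defines a measurable map $\Theta:\Omega^2\to G$. By (6) and equivariance, almost everywhere,
$$\Theta(x,z)=\Theta(y,z)\Theta(x,y),\qquad\Theta(gsx,hsy)=h\,\Theta(x,y)\,g^{-1}$$
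for $g,h\in\Gamma$ and $s\in\Lambda$.

By Fubini's theorem, for a suitable $x_0$ the map $\phi=\Theta(x_0,\cdot)$ satisfies $\phi(hy)=h\phi(y)$ and $\Theta(y,z)=\phi(z)\phi(y)^{-1}$. After multiplying $\phi$ on the right by a constant, we may assume that $\{\phi=1\}$ is not null.

The $\Lambda$-invariance of $\Theta$ shows that $\phi(sy)^{-1}\phi(y)$ is almost everywhere equal to a constant $\theta(s)$. Then $\theta:\Lambda\to G$ is a homomorphism. The projections $r_\gamma=1_{\{\phi=\gamma\}}\in\mathcal N$ sum to 1 and satisfy
$$(g,s)\cdot r_\gamma=r_{g\gamma\theta(s)^{-1}} .\tag{7}$$

By (F2), $0<\mathrm{Tr}(r_1)<\infty$. Since $\ker\theta$ fixes $r_1$, it is finite by (F1).

Finally, let $g_1,\dots,g_m\in\Gamma$ represent distinct left cosets of $\theta(\Lambda)$. The $\Lambda$-translates of $\sum_j r_{g_j}$ sum to at most $|\ker\theta|$. By (F2), $m\,\mathrm{Tr}(r_1)\le|\ker\theta|\,\mathrm{Tr}(f)$. So $\theta(\Lambda)$ has finite index in $G$. ∎

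**Proof of Theorem A.** The group $\Lambda$ is icc. Let $\mathcal E$ be the irreducible $L\Gamma$-$L\Lambda$-bimodule given by $\pi$. Its left and right dimensions are $1/t$ and $t$. Let $R$ be the hyperfinite II$_1$ factor. Put $\mathcal N=B(\mathcal E)\bar\otimes R$, with the conjugation actions of $\Gamma$ and $\Lambda$ on the first factor.

Modules over the II$_1$ factor $L\Gamma\bar\otimes R^{\rm op}$ are classified by their dimension. So $\mathcal E\otimes L^2(R)\cong\ell^2\Gamma\otimes\mathcal L$ for a right $R$-module $\mathcal L$ of finite dimension. The projection onto $\delta_1\otimes\mathcal L$ is a finite trace fundamental domain for $\Gamma$ in $\mathcal N$. The same argument applies to $\Lambda$, so $\mathcal N$ is a coupling.

Apply the preceding proof. By uniqueness, $(q_\gamma)$ is invariant under conjugation by the unitaries of either copy of $R$. Hence $\mathcal Z\subset B(\mathcal E)\otimes1$. The $r_\gamma$ are therefore projections on $\mathcal E$, and $r_1$ has finite rank $k\geq1$. The homomorphism $\theta$ is injective because $\Lambda$ is icc.

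By (7) and irreducibility, $\mathcal E=\bigoplus_{\gamma\in\Gamma\theta(\Lambda)}r_\gamma\mathcal E$. Put $\Sigma=\Gamma\cap\theta(\Lambda)$. Counting the orbits of the two groups on these summands gives
$$1/t=k\,[\theta(\Lambda):\Sigma],\qquad t=k\,[\Gamma:\Sigma].$$
Thus $t=k=1$ and $\theta(\Lambda)=\Gamma$.

Put $\delta=\theta^{-1}$, and take a unit vector $w$ in the line $r_1\mathcal E\subset L^2(L\Lambda)$. By (7), $\pi(u_h)\,w\,v_{\delta(h)}^*=\chi(h)w$ for a character $\chi$. Then $w^*w\in L^1(L\Lambda)$ is central, hence equal to 1. So $w$ is a unitary, as required. ∎

## 7. Transfer of rigidity and proof of Theorem C

**Proposition 9.** *Assume $\xi\ge3$. Let $M=A\rtimes\Gamma=B\rtimes\Lambda$ be two trace preserving crossed product decompositions of $(M,\tau)$, with $A$ and $B$ amenable. Then $B\prec A$.*

*Proof.* Suppose that $B\not\prec A$. In Steps 1–3 we use the notation of Section 3 with $P=M$ and $N=A$.

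**Step 1: $z(B,\Gamma_d)=0$ for every curve $d$.** Since $B$ is regular, Lemma 3(b) shows that these projections belong to the finite von Neumann algebra $M'$. Choose translates $d_1,d_2,\dots$ of $d$ as in (S3). For $j\neq k$ the group $\Gamma_{d_j}\cap\Gamma_{d_k}$ is finite, so Lemma 3 gives
$$z(B,\Gamma_{d_j})\,z(B,\Gamma_{d_k})=z(B,\{1\})=0 .$$
These infinitely many orthogonal projections are all conjugate to $z(B,\Gamma_d)$ by unitaries $\rho_g\in M'$. They must therefore vanish.

**Step 2: uniform tightness.** Let $\mathcal X$ be the set of equivariant unital positive maps $\Psi:C(\mathcal{PML})\to B'\cap\mathcal M$. It is compact for pointwise weak convergence. It is invariant under $\Psi\mapsto v^*\Psi(\cdot)v$ for every unitary $v\in M$ normalizing $B$.

It is also nonempty. Start with the map $f\mapsto\sum_gf(g[\lambda_0])e_{\{g^{-1}\}}$, for any point $[\lambda_0]$. By Connes' theorem, $B$ is generated by an increasing sequence of finite dimensional subalgebras. Average this map over their unitary groups and take a limit point.

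Extend each $\Psi\in\mathcal X$ to Borel functions, and put $\nu_\Psi=\langle\Psi(\cdot)\hat1,\hat1\rangle$. By Step 1 and Lemma 3(d), $\Psi$ vanishes on $\kappa^{-1}(\sigma)$ for every $\sigma\in\mathcal S$. Hence $\nu_\Psi(Z)=1$.

The complement of $Z$ is the countable union of the closed sets $\{i(\cdot,c)=0\}$. By Dini's theorem on $\mathcal X$, each of them has open neighbourhoods whose $\nu_\Psi$-measure is arbitrarily small, uniformly in $\Psi$. So for every $\varepsilon>0$ there is a compact set $F\subset Z$ with
$$\nu_\Psi(F)\ge1-\varepsilon^2\quad\text{for all }\Psi\in\mathcal X.\tag{8}$$

**Step 3: a uniform estimate on the normalizer.** Let $D=g\Gamma_dh$ and $\varepsilon>0$. We claim that there is a finite set $D_0\subset D$ such that
$$\|e_D\hat v\|^2\le2\varepsilon+\|e_{D_0}\hat v\|\quad\text{for every unitary }v\text{ normalizing }B.\tag{9}$$

Take $F$ as in (8), fix $\Psi\in\mathcal X$, and put $T=\Psi(1_F)$. Applying (8) to $v^*\Psi(\cdot)v$ gives $\langle(1-T)\hat v,\hat v\rangle\le\varepsilon^2$. Since $0\le T\le1$, it follows that $\|(1-T)\hat v\|\le\varepsilon$.

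By Lemma 2 applied to $hF$, the family $(kF)_{k\in D}$ has bounded multiplicity. Therefore
$$\mathrm{Tr}(e_DTe_D)=\sum_{k\in D}\langle T\hat u_k,\hat u_k\rangle=\sum_{k\in D}\nu_\Psi(kF)<\infty .$$
Choose a finite $D_0\subset D$ with $\|Te_{D\setminus D_0}\|_{2,\mathrm{Tr}}\le\varepsilon$.

We have $e_D\hat v=\hat x$, where $x=u_gE_{A\rtimes\Gamma_d}(u_g^*vu_h^*)u_h$ is a contraction. Hence
$$\|Te_{D\setminus D_0}\hat x\|=\|Te_{D\setminus D_0}\,x\,e_A\|_{2,\mathrm{Tr}}\le\varepsilon .$$
Now (9) follows from the identity
$$\|e_D\hat v\|^2=\langle(1-T)\hat v,\hat x\rangle+\langle\hat v,Te_{D\setminus D_0}\hat x\rangle+\langle\hat v,Te_{D_0}\hat v\rangle .$$

**Step 4: the comultiplication.** From now on put $P=M\bar\otimes M=N\rtimes\Gamma$, where $N=M\bar\otimes A$. Define
$$\Delta:M\to P,\qquad\Delta(bv_s)=bv_s\otimes v_s\qquad(b\in B,\ s\in\Lambda).$$

We check that the $\Delta(M)$-$N$-bimodule $L^2(P)$ is weakly coarse; compare [IPV]. Put $N_0=M\otimes1$, and let $(b_j)$ be an orthonormal basis of $L^2(B)$. The maps $x\otimes y\mapsto\Delta(x)(y\otimes b_j)$ identify the $\Delta(M)$-$N_0$-bimodule $L^2(P)$ with a multiple of $L^2(M)\otimes_BL^2(M)$. This is weakly coarse because $B$ is amenable.

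Since $A$ is amenable, $L^2(N)$ is weakly contained in $L^2(N)\otimes_{N_0}L^2(N)$. Hence $L^2(P)$ is weakly contained in $L^2(P)\otimes_{N_0}L^2(N)$, which is a weakly coarse $\Delta(M)$-$N$-bimodule.

By (S3), choose commuting nonamenable subgroups $H_1,H_2<\Gamma$, and put $Q_j=\Delta(LH_j)$. The $Q_j$-$Q_j$-bimodule $L^2\langle P,e_N\rangle=L^2(P)\otimes_NL^2(P)$ is weakly coarse. As $H_j$ is nonamenable, it has no nonzero central vector. Thus $Q_j\not\prec N$ for $j=1,2$.

Since $Q_2\subset Q_1'\cap P$, Proposition 4 applies to $Q_1$. It gives a curve $d$ such that
$$Q_1\prec N\rtimes\Gamma_d.\tag{10}$$

**Step 5: transfer of rigidity.** We use the computation of [HPV, Lemma 4]. Let $w=\sum_sw_sv_s\in M$ be a unitary, with $w_s\in B$, so that $\sum_s\|w_s\|_2^2=1$. By (9) and the Cauchy–Schwarz inequality,
$$\|(1\otimes e_D)\widehat{\Delta(w)}\|^2=\sum_s\|w_s\|_2^2\,\|e_D\hat v_s\|^2\le2\varepsilon+\|(1\otimes e_{D_0})\widehat{\Delta(w)}\| .$$

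Since $Q_1\not\prec N$, there is a sequence of unitaries in $LH_1$ along which the last norm tends to 0 for every finite $D_0$. As $\varepsilon$ is arbitrary, the left side tends to 0 along this sequence for every $D=g\Gamma_dh$. This contradicts (10). ∎

**Proof of Theorem C.** Write $L^\infty(Y)\rtimes\Lambda=pM_0p$, where $M_0=M_k(\mathbb C)\otimes(L^\infty(X)\rtimes\Gamma)$. Put
$$M=pM_0p\,\bar\otimes\,R=(L^\infty(Y)\bar\otimes R)\rtimes\Lambda .$$
In the factor $M_0\bar\otimes R$, the projection $p\otimes1$ is unitarily conjugate to a projection $p'\in M_k(\mathbb C)\otimes1\otimes R$. This projection commutes with $\Gamma$. So $M=A\rtimes\Gamma$, where $A$ is a conjugate of the amenable algebra $p'(M_k(\mathbb C)\otimes L^\infty(X)\bar\otimes R)p'$.

Proposition 9 gives $L^\infty(Y)\bar\otimes R\prec M_k(\mathbb C)\otimes L^\infty(X)\bar\otimes R$ inside $M_0\bar\otimes R$. Apply Popa's criterion to unitaries of $L^\infty(Y)\otimes1$. This gives $L^\infty(Y)\prec M_k(\mathbb C)\otimes L^\infty(X)$ inside $M_0$, and hence $L^\infty(Y)\prec\mathbb C^k\otimes L^\infty(X)$.

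Intertwining of Cartan subalgebras in a II$_1$ factor implies their unitary conjugacy [P1, Theorem A.1]. So $L^\infty(Y)$ is unitarily conjugate to $L^\infty(X)^t$, and the two actions are stably orbit equivalent.

By [K3, Theorem 1.1], every free ergodic pmp action that is stably orbit equivalent to $\Gamma\curvearrowright X$ is virtually conjugate to it. By [K3, Theorem 1.2(ii)], an orbit equivalent action is conjugate to it when all finite index subgroups of $\Gamma$ act ergodically. ∎
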